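\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\def\G{\mathcal{G}}
\def\E{\mathbb{E}}
\def\Prob{\mathbb{P}}
\def\FF{\mathbb{F}}
\def\sm{\setminus}

\begin{document}
\title{Near Perfect Matchings in Hypergraphs of Arbitrary Density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k/2<d\le k-1$. We prove that a large $k$-uniform hypergraph has a matching missing at most $3k-2d$ vertices whenever its minimum $d$-degree is positive and at least $\frac{k-d}{k-1}+\gamma$ times its maximum $d$-degree, for any fixed $\gamma>0$. No density assumption is made. The ratio is best possible for $d=k-1$, and for $d\le k/2$ no ratio below $1$ forces a bounded number of uncovered vertices. In particular, every large design or orthogonal array of strength $d>k/2$ has a matching that is at most one block short of the trivial upper bound. This extends Montgomery's theorems on Steiner triple systems and Latin squares, and proves the matching part of a conjecture of Kelly in this range. The proof is a form of the lattice-based absorbing method in which entropy takes the place of absorbers.
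\end{abstract}

\maketitle

\section{Introduction}

A \emph{$k$-graph} $H$ is a family $E(H)$ of $k$-subsets, called edges, of a vertex set $V(H)$. A \emph{matching} is a set of pairwise disjoint edges. Throughout, $n=|V(H)|$ and $\ell\in\{0,\dots,k-1\}$ is the residue of $n$ modulo $k$. A matching of size $\lfloor n/k\rfloor$ is \emph{perfect} if $\ell=0$ and \emph{near perfect} otherwise. The degree $\deg(T)$ of a vertex set $T$ is the number of edges containing it. We write $\delta_d(H)$ and $\Delta_d(H)$ for the smallest and the largest degree of a $d$-set.

\subsection{Matchings in dense and in sparse hypergraphs}

R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS} showed that the $(k-1)$-degree threshold for a perfect matching is about $n/2$, while that for a near perfect matching is about $n/k$. Han \cite{Han1} determined the second threshold exactly. In \cite{Han2} he turned to smaller $d$, found new divisibility barriers, and bounded the thresholds by the lattice-based absorbing method. For $k/2\le d\le k-1$, Chang, Ge, Han and Wang \cite{CGHW} then determined the exact $d$-degree threshold for every matching size up to $\lfloor n/k\rfloor-1$. The asymptotic threshold for perfect matchings is now known for all $d$, following the recent proofs of Feige's conjecture (see \cite{MS}). These results have a common message: once there is no space barrier, divisibility costs only a bounded number of vertices. All of them require $H$ to be dense.

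At the other extreme are designs. A \emph{$d$-design} is a $k$-graph, possibly with repeated edges, in which all $d$-sets have the same degree $\lambda\ge1$. It is a \emph{Steiner system} if $\lambda=1$. A \emph{partite $d$-design}, or orthogonal array of strength $d$, has $k$ parts of equal size $N$. Each of its edges meets every part, and each $d$-set that meets $d$ parts has degree $\lambda$. Latin squares are the case $k=3$, $d=2$, $\lambda=1$.

Brouwer \cite{Bro} conjectured that every Steiner triple system has a matching missing at most four vertices, and the Ryser--Brualdi--Stein conjecture predicts a matching of size $N-1$ in every Latin square. After work of Keevash, Pokrovskiy, Sudakov and Yepremyan \cite{KPSY}, Montgomery \cite{Mon} proved both statements for large orders. Tang and Zhao have since counted the matchings of size $N-1$ in Latin squares (see the account in \cite[Section 2.1]{Lee}). Kelly conjectured a bound on the chromatic index which implies that, for fixed $k$ and $d$, every partite $d$-design with $\lambda=1$ has a matching of size $N-O(1)$ (see \cite[Section 1.5.3]{GK}).

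For $k\ge4$, the general bounds known to us come from the nibble and its refinements \cite{AKS,Vu,KKMO,GK}. In a Steiner system with $d>k/2$ the best of them, due to Gould and Kelly \cite{GK}, leaves $n^{1/2+o(1)}$ vertices uncovered.

\subsection{Near perfect matchings at any density}

We show that the message of the dense theory holds at every density, provided that the minimum degree is compared with the maximum degree.

\begin{theorem}\label{thm:main}
Let $k/2<d\le k-1$ and $\gamma>0$, and let $n$ be sufficiently large. Suppose that $H$ is an $n$-vertex $k$-graph with
\begin{equation}\label{eq:ratio}
\delta_d(H)\ge\left(\frac{k-d}{k-1}+\gamma\right)\Delta_d(H)>0.
\end{equation}
Then $H$ has a matching covering all but at most $3k-2d$ vertices. In particular, $H$ has a matching of size $\lfloor n/k\rfloor-1$, and it has a near perfect matching if $\ell>2(k-d)$.
\end{theorem}

For example, let $k\ge4$ and suppose that every $(k-1)$-set lies in at least one and at most $k-2$ edges. Then, for large $n$, some matching misses at most $k+2$ vertices, and there is a near perfect matching whenever $\ell\ge3$. For designs we obtain the following.

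\begin{corollary}\label{cor:design}
Let $k/2<d\le k-1$. The following hold for large $n$, uniformly in $\lambda$.
\begin{enumerate}[(i)]
\item Every $d$-design on $n$ vertices has a matching covering all but at most $3k-2d$ vertices.
\item Every partite $d$-design with parts of size $N=n/k$ has a matching of size $N-1$.
\item In both cases, if $D$ is the vertex degree and $m=\lfloor n/k\rfloor-1$, then the number of matchings of size $m$ is $\big((1+o(1))D/e^{k-1}\big)^m$.
\end{enumerate}
\end{corollary}

Thus every large Steiner quadruple system has a matching missing at most six vertices. Part (ii) proves the matching statement of Kelly's conjecture for all $d>k/2$, with $O(1)$ replaced by $1$. For $k=3$, parts (i) and (ii) recover the two theorems of Montgomery, because the order of a Steiner triple system is never $2$ modulo $3$. Our proof does not use those theorems.

Theorem~\ref{thm:main} is sharp in three respects. The first two come from the familiar space and divisibility barriers. The third comes from a divisibility barrier built on quadratic forms.

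\begin{proposition}\label{prop:sharp}
Let $k\ge3$.
\begin{enumerate}[(i)]
\item For every $\rho<1/(k-1)$ and all large $n$, there is an $n$-vertex $k$-graph with $\delta_{k-1}\ge\rho\Delta_{k-1}>0$ in which every matching misses $\Omega(n)$ vertices.
\item For $1\le d\le k-1$ and all large $n$ divisible by $k$, there is an $n$-vertex $k$-graph with $\delta_d=(1-o(1))\Delta_d>0$ and no perfect matching.
\item For $1\le d\le k/2$ and infinitely many $n$, there is an $n$-vertex $k$-graph with $\delta_d=(1-o(1))\Delta_d>0$ in which every matching misses $\Omega(\log n)$ vertices.
\end{enumerate}
\end{proposition}

Theorem~\ref{thm:main} and Corollary~\ref{cor:design} both follow from a statement about weighted hypergraphs. We treat two cases together. In the \emph{ordinary case}, every subset of $V=V(H)$ is called \emph{legal}. In the \emph{partite case}, $V$ is divided into parts $V_1,\dots,V_k$ of equal size, a set is \emph{legal} if it has at most one vertex in each part, and all edges are legal.

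Given $w\colon E(H)\to[0,\infty)$ and $T\subseteq V$, let $w(T)=\sum_{e\supseteq T}w(e)$. We say that $w$ is \emph{$(d,K)$-uniform} if
\[
|w(v)-1|\le K/n\ \text{ for all }v\in V,\qquad K^{-1}n^{1-d}\le w(T)\le Kn^{1-d}\ \text{ for all legal $d$-sets }T.
\]
The \emph{weight} of a matching $M$ is $\prod_{e\in M}w(e)$.

\begin{theorem}\label{thm:weight}
Fix $k/2<d\le k-1$ and $K\ge1$, and let $H$ be an $n$-vertex $k$-graph with a $(d,K)$-uniform weighting. Then the weights of the matchings of size $\lfloor n/k\rfloor-1$ sum to
\[
\exp\big(-(k-1)n/k+o(n)\big).
\]
In the ordinary case, if $\ell>2(k-d)$, the same holds for the matchings of size $\lfloor n/k\rfloor$.
\end{theorem}

\subsection{Lattices without absorbers}

The lattice generated by the edges governs divisibility in the theory of Keevash and Mycroft \cite{KM} and in Han's absorbing method \cite{Han3,Han2}. There it is a lattice in a space of bounded dimension, and density is needed both to define it and to build absorbers. We work in $\mathbb{Z}^V$ and build no absorbers.

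The main tool is Lemma~\ref{lem:abs}. It says that if a large vertex set $U$ has nearly as many perfect matchings as its degrees allow, then almost all edges are \emph{good}, in the following sense. Whenever a set $F\subseteq U$ is a short signed sum of good edges, $U\sm F$ still has many perfect matchings. To prove this, we colour the edges of a random perfect matching of $U$ red or blue. The law of the set of red vertices turns out to be almost invariant under adding or deleting a good edge.

The hypothesis $d>k/2$ enters only in Lemma~\ref{lem:relation}, which finds a short signed sum that enlarges $U$. We start from the random greedy process and enlarge $U$ repeatedly, losing only a polynomial factor in the count each time.

Several ingredients are known. Lemma~\ref{lem:greedy} is a weighted form of the standard count by the random greedy process \cite{BB,GJKKL}. Lemma~\ref{lem:upper} is a variant of Luria's entropy bound \cite{Lur}, which builds on Radhakrishnan's work \cite{Rad}. The idea that nearly maximal entropy forces evenly distributed edge probabilities comes from Johansson, Kahn and Vu \cite{JKV}. Fractional matchings in links are used to build perfect fractional matchings in \cite{AFHRRS,KOT}. We prove everything that we need.

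\medskip
Proposition~\ref{prop:sharp} is proved in Section 2 and Theorem~\ref{thm:weight} in Section 3. In Section 4 we deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:design}.

\medskip
\noindent\textbf{Notation.} We put $s=k-d$. Asymptotic notation refers to $n\to\infty$ with $k,d,K,\gamma$ fixed, and logarithms are natural. In sums, a vertex set stands for its indicator vector in $\mathbb{Z}^V$. For a weighting $q$ of $k$-sets, $Z_q(U)$ is the sum of the $q$-weights of all partitions of $U$ into $k$-sets, with $Z_q(\emptyset)=1$. Non-edges have $w$-weight zero, and we write $Z$ for $Z_w$.

\section{Proof of Proposition~\ref{prop:sharp}}

\begin{proof}[Proof of (i) and (ii)]
For (i), take $X\subseteq V$ of size $\lfloor(1/k-\varepsilon)n\rfloor$, and let the edges be the $k$-sets with an odd number of vertices in $X$. Every $(k-1)$-set has degree $|X|-O(1)$ or $n-|X|-O(1)$, so $\delta_{k-1}\ge\rho\Delta_{k-1}$ if $\varepsilon$ is small. Every edge meets $X$, so every matching misses at least $k\varepsilon n$ vertices.

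For (ii), let $|X|=n/2+O(1)$ be odd, and let the edges be the $k$-sets with an even number of vertices in $X$. All $d$-sets have degree $(1/2+o(1))\binom{n}{k-d}$, and no matching covers $X$.
\end{proof}

\begin{proof}[Proof of (iii)]
Fix a prime $p\ge k$ and distinct $a_1,\dots,a_k\in\FF_p$. Put $q=p^2$, and choose $b_i\in\FF_q$ with $b_i^2=\prod_{j\ne i}(a_i-a_j)^{-1}$. Consider the generalized Reed--Solomon code
\[
\mathcal C=\{(b_1f(a_1),\dots,b_kf(a_k)): f\in\FF_q[x],\ \deg f<d\}.
\]
Any $d$ coordinates of a random codeword are independent and uniform. By Lagrange interpolation, $\sum_i b_i^2g(a_i)=0$ whenever $\deg g\le k-2$. Since $2d-2\le k-2$, any two codewords, equal or not, are orthogonal.

Let $m$ be large and $X=\FF_q^m$. Form an $m\times k$ matrix whose rows are independent random codewords, and list its columns in random order as $x_1,\dots,x_k\in X$. The law $\sigma$ of this tuple is symmetric, any $d$ of the $x_i$ are independent and uniform, and $\sum_i x_ix_i^{\mathsf T}=0$ always.

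Put $N=p|X|^{d+1}$. For each $x\in X$ take $N$ vertices with label $x$, and add one further vertex for each of the $m$ standard basis vectors. Then $n=\Theta(|X|^{d+2})$, so $m=\Theta(\log n)$. Make each $k$-set an edge independently, with probability equal to the value of $\sigma$ on its labels. Every $d$-set has expected degree
\[
(1+o(1))\frac{N^{k-d}}{(k-d)!\,|X|^{d}}=\Omega(|X|).
\]
By Chernoff's bound, some outcome has $\delta_d=(1-o(1))\Delta_d>0$.

Write $x_v$ for the label of $v$. The sum of the matrices $x_vx_v^{\mathsf T}$ over any edge is zero. Their sum over all vertices is the $m\times m$ identity matrix, because $p\mid N$. Hence their sum over the vertices missed by a matching has rank $m$, and there are at least $m$ such vertices.
\end{proof}

\section{Proof of Theorem~\ref{thm:weight}}

Throughout this section $w$ is a $(d,K)$-uniform weighting of $H$. Summing over the legal $d$-sets that contain $T$ gives
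\begin{equation}\label{eq:deg}
w(T)=\Theta(n^{1-|T|})\qquad\text{for every legal $T$ with }0\le|T|\le d.
\end{equation}
As $d\ge2$, it follows that
\begin{equation}\label{eq:pair}
w(v)=1+O(1/n)\quad\text{and}\quad w(\{u,v\})=O(1/n)\qquad\text{for all distinct }u,v\in V.
\end{equation}
Sections 3.1 and 3.2 use only \eqref{eq:pair}.

\subsection{Counting matchings}

\begin{lemma}\label{lem:greedy}
Let $c=1/(24k)$. There is a set $U\subseteq V$ with $n^{1-c}\le|V\sm U|\le n^{1-c}+k$ and
\[
\log Z(U)\ge-(k-1)n/k-o(n).
\]
\end{lemma}

\begin{proof}
Let $m=\lfloor(1-n^{-c})n/k\rfloor$ and $U_0=V$. Given $U_i$, let $W_i$ be the total weight of the edges inside $U_i$. Choose such an edge $e$ with probability $w(e)/W_i$, and put $U_{i+1}=U_i\sm e$. For $0\le i\le m$ and every $v\in V$, define
\[
p_i=1-\frac{ki}{n},\qquad \eta_i=n^{-1/3}p_i^{-4k},\qquad
X_i(v)=p_i^{1-k}\sum_{e\ni v,\ e\sm\{v\}\subseteq U_i}w(e).
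\]
Note that $p_i\ge n^{-c}$ and $\eta_i\le n^{-1/6}$. We stop the process as soon as $|X_i(v)-1|>\eta_i$ for some $v$.

Suppose that it has not stopped at time $i$. Then $W_i=(1\pm\eta_i)np_i^k/k$. By \eqref{eq:pair}, the edges inside $U_i$ that meet a given $(k-1)$-subset of $U_i$ have total weight $(1\pm\eta_i)(k-1)p_i^{k-1}+O(1/n)$. So the next edge meets this subset with probability $(1\pm3\eta_i)k(k-1)/(np_i)$. Since
\[
(p_i/p_{i+1})^{k-1}=1+\frac{k(k-1)}{np_i}+O\big((np_i)^{-2}\big),
\]
the conditional expectation of $X_{i+1}(v)-X_i(v)$ has absolute value at most $4k^2\eta_i/(np_i)\le\eta_{i+1}-\eta_i$.

Thus the two stopped sequences $\pm(X_i(v)-1)-\eta_i$ are supermartingales. They start below $-n^{-1/3}/2$, and by \eqref{eq:pair} their increments are $O(n^{-1}p_i^{-k})=O(n^{-23/24})$. By Azuma's inequality, each becomes positive with probability $\exp(-\Omega(n^{1/4}))$. So with probability at least $1/2$ the process completes $m$ steps.

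A completed run $(e_0,\dots,e_{m-1})$ has probability $\prod_i w(e_i)/W_i$, and each matching arises from at most $m!$ runs. As $\prod_{i<m}(np_i/k)\ge m!$, the weights of the matchings of size $m$ sum to at least
\[
\frac{1}{2\,m!}\prod_{i<m}(1-n^{-1/6})\frac{np_i^k}{k}\ \ge\ e^{-o(n)}\prod_{i<m}p_i^{k-1}=e^{-(k-1)n/k-o(n)}.
\]
There are only $\binom n{km}=e^{o(n)}$ choices for the set of covered vertices, so one of them is as required.
\end{proof}

\begin{lemma}\label{lem:upper}
Let $|U|=km$. Let $q$ be a nonnegative weighting of the $k$-subsets of $U$, with total weight $Q$, such that $q(\{u,v\})\le\kappa=O(1/m)$ for all distinct $u,v$. Then
\[
\log Z_q(U)\le Q-km+o(m).
\]
\end{lemma}

\begin{proof}
Assume that $Z_q(U)>0$. Choose a partition $M$ of $U$ into $k$-sets with probability proportional to its weight, and order it uniformly at random as $e_1,\dots,e_m$. Let $Q_j$ be the total weight inside $U_j=e_1\cup\dots\cup e_j$.

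A given sequence has probability $\prod_jq(e_j)/(m!Z_q(U))$. On the other hand, the numbers $\prod_jq(e_j)/Q_j$ sum to at most $1$ over all sequences, since they are the probabilities of choosing $e_m,e_{m-1},\dots,e_1$ in the random greedy process. Two applications of Jensen's inequality give
\[
\log\big(m!Z_q(U)\big)\le\sum_{j}\E\log Q_j\le\sum_j\log\E Q_j.
\]

Condition on $M$. A $k$-set that meets $k$ members of $M$ lies in $U_j$ with probability at most $(j/m)^k$. The other $k$-sets have total weight at most $k^2\kappa m$, and each lies in $U_j$ with probability at most $j/m$. Hence $\E Q_j\le Q(j/m)^k+k^2\kappa j$. With $a=\max\{Q/m,1/e\}$ we obtain
\[
\log Z_q(U)\le m\log a+\sum_{j=1}^m\log\big((j/m)^{k-1}+ek^2\kappa\big)\le m\log a-(k-1)m+o(m).
\]
Finally, $\log a\le Q/m-1$.
\end{proof}

\subsection{The lattice of good edges}

Fix a function $\theta=\theta(n)$ tending to $0$. Call $U\subseteq V$ \emph{rich} if
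\[
|V\sm U|\le\theta n\qquad\text{and}\qquad\log Z(U)\ge-(k-1)n/k-\theta n.
\]
In this subsection and the next, the $o(\cdot)$ terms may depend on $\theta$, but not on $U$, $H$ or $w$.

\begin{lemma}\label{lem:abs}
Fix $r\in\mathbb N$. For every rich set $U$ there is a set $\G$ of edges inside $U$ with the following properties.
\begin{enumerate}[(a)]
\item The edges of $H$ outside $\G$ have total weight $o(n)$.
\item If $F\subseteq U$ is a signed sum of at most $r$ edges of $\G$, with repetitions allowed, then $Z(U\sm F)\ge c_r Z(U)$. Here $c_r>0$ depends only on $k$ and $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m=|U|/k$. Choose a perfect matching $M$ of $H[U]$ with probability proportional to its weight. Colour its edges red or blue, independently and uniformly, and let $S$ be the union of the red edges. The law of $S$ is
\begin{equation}\label{eq:mu}
\mu(S)=2^{-m}Z(S)Z(U\sm S)/Z(U).
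\end{equation}
For an edge $e\subseteq U$, let $p_S(e)=\Prob(e\in M\mid S)$, defined arbitrarily if $\mu(S)=0$. Let $q_S(e)=2^{k-1}w(e)$ if $e\subseteq S$ or $e\subseteq U\sm S$, and $q_S(e)=0$ otherwise. Given $S$, the matching $M$ is chosen with probability proportional to its $q_S$-weight.

\begin{claim}\label{clm:flat}
$\sum_{e\subseteq U}\E\,|p_S(e)-q_S(e)|=o(n)$.
\end{claim}

\begin{proof}
By \eqref{eq:mu}, we have $Z_{q_S}(U)=2^{km}\mu(S)Z(U)$. Since $U$ has $2^{km}$ subsets, $\mu(S)\ge2^{-km}/n$ with probability at least $1-1/n$. As $U$ is rich, this inequality implies
\begin{equation}\label{eq:S1}
\log Z_{q_S}(U)\ge-(k-1)m-o(n).
\end{equation}

Next, condition on $M$. An edge that meets $k$ edges of $M$ is monochromatic with probability $2^{1-k}$. By \eqref{eq:pair}, the other edges inside $U$ have total $w$-weight $O(1)$, and all edges inside $U$ together have $w$-weight at most $m+O(1)$. So $\sum_eq_S(e)$ has conditional mean at most $m+O(1)$. Changing one colour changes this sum by $O(1)$. By Azuma's inequality, with probability $1-o(1)$,
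\begin{equation}\label{eq:S2}
\sum_eq_S(e)\le m+o(n).
\end{equation}

Suppose that $S$ satisfies \eqref{eq:S1} and \eqref{eq:S2}. Let $h(e)$ be the sign of $p_S(e)-q_S(e)$, fix $\tau\in(0,1)$, and put $q'(e)=q_S(e)\exp(\tau h(e))$. We apply Lemma~\ref{lem:upper} to $q'$. Using \eqref{eq:S2} and the bound $\exp(x)\le1+x+x^2$ for $|x|\le1$, we get
\[
\log Z_{q'}(U)\le-(k-1)m+\tau\sum_eq_S(e)h(e)+\tau^2m+o(n).
\]
In the other direction, Jensen's inequality gives
\[
\log\frac{Z_{q'}(U)}{Z_{q_S}(U)}=\log\E\Big[\exp\Big(\tau\sum_{e\in M}h(e)\Big)\,\Big|\,S\Big]\ge\tau\sum_ep_S(e)h(e).
\]
Together with \eqref{eq:S1}, these yield $\sum_e|p_S(e)-q_S(e)|\le\tau m+o(n)/\tau$. For every other $S$ with $\mu(S)>0$ the sum is $O(n)$. Since $\tau$ is arbitrary, the claim follows.
\end{proof}

\noindent\emph{The good edges.} Choose $\xi=o(1)$ so that the sum in Claim~\ref{clm:flat} is at most $\xi^2n$. Start with the edges $e\subseteq U$ of positive weight for which
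\begin{equation}\label{eq:good}
\E\,|p_S(e)-q_S(e)|\le\xi w(e).
\end{equation}
The other edges of $H$ have total weight $o(n)$. As long as there is a vertex at which the retained edges have positive total weight less than $1/(2k)$, discard all of them. Let $\G$ be the set of edges that remain.

Suppose that $j$ vertices are treated in this way. Then the weight outside $\G$ is at most $o(n)+j/(2k)$. It is also at least $(1-o(1))j/k$, since no edge of $\G$ contains a treated vertex. So $j=o(n)$, and (a) holds. Moreover, by \eqref{eq:pair},
\begin{equation}\label{eq:avoid}
\text{if $v$ lies in an edge of $\G$, then some edge of $\G$ through $v$ avoids any given $O(1)$ other vertices.}
\end{equation}

We record two properties of an edge $e\in\G$. First, changing the colour of $e$ shows that $\mu(X\cup e)p_{X\cup e}(e)=\mu(X)p_X(e)$ for all $X\subseteq U\sm e$. As $q_{X\cup e}(e)=q_X(e)=2^{k-1}w(e)$, the triangle inequality and \eqref{eq:good} give
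\begin{equation}\label{eq:inv}
\sum_{X\subseteq U\sm e}|\mu(X\cup e)-\mu(X)|\le\xi.
\end{equation}
Second, call a set $S$ with $e\subseteq S\subseteq U$ \emph{$e$-regular} if $\mu(S)>0$ and $1\le Z(S\sm e)/Z(S)\le2^k$. If $e\subseteq S$ and $\mu(S)>0$, then $p_S(e)=w(e)Z(S\sm e)/Z(S)$. If such an $S$ is not $e$-regular, then $|p_S(e)-q_S(e)|\ge w(e)$. Hence
\begin{equation}\label{eq:reg}
\Prob(S\text{ contains $e$ and is not $e$-regular})\le\xi.
\end{equation}

\smallskip
\noindent\emph{From a signed sum to a sequence of sets.} Let $F$ be as in (b). We claim that there are sets $\emptyset=F_0,F_1,\dots,F_t=F$, with $t\le(2k+1)r$, such that each arises from the previous one by adding an edge of $\G$ disjoint from it, or by deleting an edge of $\G$ contained in it.

Write $F=\sum_ie_i-\sum_jf_j$. For each $j$ and each $v\in f_j$, use \eqref{eq:avoid} to choose an edge $g_{j,v}\in\G$ through $v$. We make the sets $g_{j,v}\sm\{v\}$ disjoint from each other and from all the edges $e_i$ and $f_{j'}$. Now proceed in two phases.
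\begin{itemize}
\item For each $j$ in turn, add the $k$ edges $g_{j,v}$ and then delete $f_j$.
\item For each $i$ in turn, add $e_i$. Then, for each $v\in e_i$, delete one edge $g_{j,v}$ that has not yet been deleted, if there is one.
\end{itemize}
After the first phase the current set is the union of the sets $g_{j,v}\sm\{v\}$. Suppose that a vertex $v$ lies in $a$ of the $e_i$ and in $b$ of the $f_j$, so that $a-b\in\{0,1\}$. The first $b$ times that $v$ is added in the second phase, it is deleted again before the next $e_i$ is added. So every step is permitted, every $g_{j,v}$ is eventually deleted, and we end with $F$.

\smallskip
\noindent\emph{Moving along the sequence.} Let $W=F_0\cup\dots\cup F_t$, so that $|W|\le kt$. For $X\subseteq U\sm W$, put $S_i(X)=X\cup(W\sm F_i)$. The sets $S_{i-1}(X)$ and $S_i(X)$ differ by an edge $h_i\in\G$ that does not depend on $X$. By \eqref{eq:inv},
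\[
\sum_X|\mu(S_i(X))-\mu(S_0(X))|\le t\xi\qquad\text{for }0\le i\le t.
\]
Also $\sum_X\mu(S_0(X))=\Prob(W\subseteq S)\ge2^{-kt}$, because $W$ meets at most $kt$ edges of $M$.

Let $\mathcal X$ be the family of those $X$ such that, for every $i$, the larger of $S_{i-1}(X)$ and $S_i(X)$ is $h_i$-regular. By \eqref{eq:reg} and the last two estimates,
\[
\sum_{X\in\mathcal X}\mu(S_0(X))\ge2^{-kt}-t(t+1)\xi\ge2^{-kt-1}.
\]
For $X\in\mathcal X$, regularity gives $Z(S_t(X))\ge2^{-kt}Z(S_0(X))$. Moreover, $S_t(X)$ and $U\sm S_0(X)$ partition $U\sm F$. A perfect matching of $U\sm F$ has at most $2^m$ red--blue colourings, so \eqref{eq:mu} gives
\[
2^mZ(U\sm F)\ge\sum_{X\in\mathcal X}Z(S_t(X))Z(U\sm S_0(X))\ge2^{m-kt}Z(U)\sum_{X\in\mathcal X}\mu(S_0(X))\ge2^{m-2kt-1}Z(U).
\]
This proves (b).
\end{proof}

\subsection{Short relations}

Put $b=2s+1$ in the ordinary case and $b=k$ in the partite case. Since $d>k/2$, we have $s+1\le d$ and $b\le k$.

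\begin{lemma}\label{lem:relation}
There is $r=r(k)$ with the following property. Let $U\subseteq V$, and let $\G$ be a set of edges inside $U$ such that the edges outside $\G$ have total weight $o(n)$. Let $L\subseteq V\sm U$ have $k+b$ vertices, with two in each part in the partite case. Then there are pairwise disjoint edges $f_v\ni v$ for $v\in L$, and a set $R$ of $b$ vertices, such that:
\begin{enumerate}[(a)]
\item $w(f_v)\ge n^{-k}$ for all $v\in L$;
\item $Y=\bigcup_{v\in L}(f_v\sm\{v\})$ and $R$ are disjoint subsets of $U$;
\item $Y\cup R$ is a signed sum of at most $r$ edges of $\G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\zeta=o(1)$ so that the weight outside $\G$ is at most $\zeta^2n$. Call a vertex \emph{typical} if the edges through it that are not in $\G$ have total weight at most $\zeta$. All but $o(n)$ vertices are typical, and typical vertices lie in $U$.

We choose the edges $f_v$ one at a time. By \eqref{eq:pair}, the edges through $v$ that contain another vertex which is atypical or already used have total weight $o(1)$. So do the edges through $v$ of weight less than $n^{-k}$. Hence we can satisfy (a) with all vertices of $Y$ typical. We also fix an edge $e^*\in\G$ whose vertices are all typical.

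We find $R$ by a random experiment with $O(k^2)$ steps, each of which may abort it. Write $x\equiv x'$ if $x-x'$ is a signed sum of edges of $\G$. The number of edges involved will always be bounded in terms of $k$. A random legal set $A$ of fixed size $j$ is \emph{spread} if $\Prob(A=a)=O(n^{-j})$ for every $j$-set $a$. In the partite case, the set of parts met by each of our random sets is fixed in advance, and we call it the \emph{type}.

\smallskip
\noindent\emph{Flips.} Let $A$ be spread, of size $j$. There are two kinds of flip.
\begin{itemize}
\item For a \emph{plain flip}, we require $s\le j\le d$ and put $T=A$.
\item For a \emph{flip through a fixed typical vertex $y$}, we require $s\le j\le d-1$ and put $T=A\cup\{y\}$. We abort if $y\in A$, which has probability $O(1/n)$. In the partite case we also require that the part containing $y$ is not in the type of $A$.
\end{itemize}
Choose an edge $e\supseteq T$ with probability $w(e)/w(T)$, and abort if $e\notin\G$. Otherwise the result of the flip is $B=e\sm T$, and $B\equiv-T$.

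We check that a flip aborts with probability $o(1)$ and that $B$ is spread. In a plain flip, \eqref{eq:deg} shows that each edge $e$ is chosen with probability $O(w(e)/n)$. So $\Prob(e\notin\G)=o(1)$. As $|B|=k-j\le d$, we also have
\[
\Prob(B=a)=O(w(a)/n)=O(n^{-|a|}).
\]
In a flip through $y$, each edge $e\ni y$ is chosen with probability $O(w(e))$. So $\Prob(e\notin\G)=O(\zeta)$. As $|B|+1=k-j\le d$, we also have
\[
\Prob(B=a)=O\big(w(a\cup\{y\})\big)=O(n^{-|a|}).
\]

\smallskip
\noindent\emph{Adding and subtracting a vertex.} Combining two flips gives the following operations on a spread set $A$, for any fixed typical vertex $y$.
\begin{itemize}
\item If $s\le|A|\le d-1$, we can \emph{add $y$}, by a flip through $y$ followed by a plain flip. The result is a spread set $A'\equiv A+y$ of size $|A|+1$.
\item If $s+1\le|A|\le d$, we can \emph{subtract $y$}, by a plain flip followed by a flip through $y$. The result is a spread set $A'\equiv A-y$ of size $|A|-1$.
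\end{itemize}
In both operations the intermediate set has size between $s$ and $d-1$, so the second flip is permitted. In the partite case, adding $y$ requires that its part is not in the type, and inserts that part. Subtracting $y$ requires that its part is in the type, and removes that part.

\smallskip
\noindent\emph{The experiment.} Choose an edge $e_0$ with probability proportional to its weight, and abort if $e_0\notin\G$. Split it as $e_0=A_0\cup R_1$ in the way specified below. Both pieces have size at most $d$, so they are spread by \eqref{eq:deg}. Starting from $A_0$, we subtract every vertex of $Y$ once, and add the vertices of $e^*$ equally often. If $R_2$ is the final set, then $R_2\equiv A_0-Y\equiv-R_1-Y$, that is,
\begin{equation}\label{eq:rel}
Y+R_1+R_2\equiv0.
\end{equation}

In the ordinary case, let $A_0$ be a random $d$-subset of $e_0$, so that $|R_1|=s$. First subtract $d-s$ vertices of $Y$. Then alternately add and subtract until $Y$ is exhausted, beginning and ending with an addition. The number of additions is
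\[
|Y|-(d-s)+1=(k-1)(k+2s+1)-d+s+1.
\]
This is divisible by $k$ because $d+s=k$, so the vertices of $e^*$ can indeed be used equally often. We end with $|R_2|=s+1$. The last flip extends a $(d-1)$-set $B$ to an edge. Given everything that precedes it, a vertex $z\notin B$ lies in that edge with probability $w(B\cup\{z\})/w(B)=O(1/n)$. Hence $R_1\cap R_2=\emptyset$ with probability $1-o(1)$.

In the partite case, $Y$ has $2k-2$ vertices in each part. Let $A_0=e_0\cap(V_1\cup\dots\cup V_s)$, and read the indices of the parts modulo $k$. For $i=1,\dots,k(2k-2)$, add the vertex of $e^*$ in $V_{i+s}$ and then subtract an unused vertex of $Y$ in $V_i$. Round $i$ changes the type from $\{V_i,\dots,V_{i+s-1}\}$ to $\{V_{i+1},\dots,V_{i+s}\}$, so all operations are permitted. The set $R_2$ has the same type as $A_0$, and is therefore disjoint from $R_1$.

In both cases the experiment is completed with probability $1-o(1)$. Being spread, $R_1$ and $R_2$ avoid $Y$ with probability $1-o(1)$. They lie in edges of $\G$, and hence in $U$. So for some outcome the set $R=R_1\cup R_2$ has $b$ vertices and satisfies (b). Then (c) follows from \eqref{eq:rel}.
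\end{proof}

\subsection{Proof of Theorem~\ref{thm:weight}}

\begin{proof}[Proof of Theorem~\ref{thm:weight}]
Let $m$ be one of the matching sizes in the theorem. There are at most $n^{2k}$ sets $U$ of size $km$, and the edges inside each have total weight at most $m+O(1)$. So the upper bound follows from Lemma~\ref{lem:upper}.

For the lower bound, take the set $U_0$ given by Lemma~\ref{lem:greedy}, with $\log Z(U_0)\ge-(k-1)n/k-\theta_0n$ for some positive $\theta_0=o(1)$. Define richness using $\theta=\theta_0+3k^2n^{-c}\log n$. Then $U_0$ is rich.

Suppose that $U$ is rich and $|V\sm U|\ge k+b$. In the partite case $V\sm U$ meets all parts equally, because $H[U]$ has a perfect matching. So in both cases we can choose $L$ as in Lemma~\ref{lem:relation}. Let $r$ be the constant of that lemma, and let $\G$ be given by Lemma~\ref{lem:abs}. Lemma~\ref{lem:relation} now provides the edges $f_v$ and the sets $Y$ and $R$. The set $U'=(U\sm R)\cup L$ is the disjoint union of $U\sm(Y\cup R)$ and the edges $f_v$. Therefore $|U'|=|U|+k$ and
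\[
Z(U')\ge Z\big(U\sm(Y\cup R)\big)\prod_{v\in L}w(f_v)\ge c_rn^{-2k^2}Z(U)\ge n^{-3k^2}Z(U).
\]

We repeat this step, starting from $U_0$. There are at most $n^{1-c}$ steps, so by the choice of $\theta$ every set that occurs is rich. Hence there is a rich set with exactly $j$ vertices outside it, for every $j\equiv n\pmod k$ with $b\le j\le|V\sm U_0|$. Since $b\le k$, we may always take $j=k+\ell$. In the ordinary case we may take $j=\ell$ if $\ell>2s$. This proves the lower bound.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

It remains to turn the degree ratio into a uniform weighting. The next lemma does not need $d>k/2$.

\begin{lemma}\label{lem:frac}
Let $2\le d\le k-1$ and $\gamma>0$. There is $K=K(k,\gamma)$ such that every large $k$-graph satisfying \eqref{eq:ratio} has a $(d,K)$-uniform weighting.
\end{lemma}

\begin{proof}
Write $\delta=\delta_d(H)$ and $\Delta=\Delta_d(H)$. By \eqref{eq:ratio}, there is $\beta=\beta(k,\gamma)\in(0,1)$ with $1+s\Delta/\delta\le k-2\beta$.

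Fix a $(d-1)$-set $P$. Its link is the $(s+1)$-graph on $V\sm P$ whose edges are the sets $f$ with $P\cup f\in E(H)$. A vertex $v$ has degree $D(v)=\deg(P\cup\{v\})\in[\delta,\Delta]$ in the link. Give each edge $f$ of the link the weight $\omega(f)=1/\max_{v\in f}D(v)$. The total weight at each vertex is then at most $1$, so $\nu=\sum_f\omega(f)$ is at most $n$. On the other hand,
\[
n-d+1=\sum_f\sum_{v\in f}\frac1{D(v)}\le\sum_f\Big(\omega(f)+\frac s\delta\Big)\le\Big(1+\frac{s\Delta}{\delta}\Big)\nu.
\]
So $\nu\ge n/(k-\beta)$ for large $n$. Consider the probability distribution $\lambda_P=\omega/\nu$ and its marginals $m_P(v)=\sum_{f\ni v}\lambda_P(f)$. They satisfy
\begin{equation}\label{eq:link}
\lambda_P(f)=\Theta\Big(\frac1{n\Delta}\Big),\qquad 0\le m_P(v)\le\frac{k-\beta}{n},\qquad\sum_{v\in V}m_P(v)=s+1.
\end{equation}

We now choose a distribution on the sets $P$ that makes all vertex weights almost equal. For a tuple $x\in V^{d-1}$ with distinct entries, let $P(x)$ be the set of its entries, and put $m_x=m_{P(x)}$. For the other tuples put $m_x(v)=(s+1)/n$ for all $v$. As $s+1\le k-1$, the last two statements in \eqref{eq:link} hold for every $m_x$.

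Let $\Pi$ be the compact convex set of probability vectors $\pi$ on $V$ with $\beta/(kn)\le\pi(v)\le k/n$ for all $v$. Write $\pi(x)=\prod_i\pi(x_i)$, and define
\[
\Phi(\pi)(v)=\frac1{d-1}\Big(\frac kn-\sum_{x\in V^{d-1}}\pi(x)m_x(v)\Big).
\]
By \eqref{eq:link} and the identity $k-(s+1)=d-1$, the continuous map $\Phi$ sends $\Pi$ to itself. By Brouwer's fixed point theorem there is $\pi\in\Pi$ with
\begin{equation}\label{eq:fix}
(d-1)\pi(v)+\sum_x\pi(x)m_x(v)=\frac kn\qquad\text{for all }v\in V.
\end{equation}

For $e\in E(H)$, let
\[
w(e)=\frac nk\sum_x\pi(x)\,\lambda_{P(x)}\big(e\sm P(x)\big),
\]
where $x$ runs over the $(d-1)$-tuples of distinct vertices of $e$. Then $w(v)$ equals $n/k$ times the left side of \eqref{eq:fix}, except that the tuples with a repeated entry are omitted. Those tuples contribute $O(n^{-2})$ to that side, so $w(v)=1+O(1/n)$.

Finally, \eqref{eq:link} gives $w(e)=\Theta(n^{1-d}/\Delta)$ for every edge $e$. Every $d$-set $T$ has degree $\Theta(\Delta)$, so $w(T)=\Theta(n^{1-d})$.
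\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:frac} and then Theorem~\ref{thm:weight}. There is a matching missing exactly $k+\ell$ vertices, and if $\ell>2s$ there is one missing exactly $\ell$ vertices. In either case some matching misses at most $k+2s=3k-2d$ vertices.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:design}]
Let $w(e)$ be the multiplicity of $e$ divided by $D$. Then $w(v)=1$ for every vertex $v$. Double counting gives $D=\Theta(\lambda n^{d-1})$, so $w$ is $(d,K)$-uniform for some $K=K(k)$. The number of matchings of size $m$, with repeated edges regarded as distinct, is $D^m$ times the sum of their weights. All three statements now follow from Theorem~\ref{thm:weight}.
\end{proof}

\section{Concluding Remarks}

We have determined the optimal ratio in \eqref{eq:ratio} only for $d=k-1$. For smaller $d$, the $k$-graph consisting of all $k$-sets that meet a fixed set of $(1/k-\varepsilon)n$ vertices shows that the optimal ratio is at least $1-(1-1/k)^{k-d}$. It would be interesting to close the gap between this value and $(k-d)/(k-1)$.

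Some restriction on $\ell$ is needed for a near perfect matching, even when $d=k-1$. For odd $m\ge3$, the triples of nonzero vectors of $\FF_2^m$ with sum zero form a Steiner triple system with $\ell=1$. The vertices missed by a matching sum to zero, so no matching misses exactly one vertex. We do not know whether the condition $\ell>2(k-d)$ can be weakened. Our results also leave open the existence of perfect matchings in designs, and in particular Ryser's conjecture for Latin squares of odd order.

For $2\le d\le k/2$, Lemmas~\ref{lem:frac} and~\ref{lem:greedy} show that \eqref{eq:ratio} forces a matching missing $O(n^{1-c})$ vertices, while Proposition~\ref{prop:sharp}(iii) gives a lower bound of order $\log n$. The true order of magnitude in this range remains open.

\begin{thebibliography}{99}

\bibitem{AFHRRS} N. Alon, P. Frankl, H. Huang, V. R\"odl, A. Ruci\'nski and B. Sudakov, \emph{Large matchings in uniform hypergraphs and the conjectures of Erd\H{o}s and Samuels}, J. Combin. Theory Ser. A \textbf{119} (2012), 1200--1215.

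\bibitem{AKS} N. Alon, J.-H. Kim and J. Spencer, \emph{Nearly perfect matchings in regular simple hypergraphs}, Israel J. Math. \textbf{100} (1997), 171--187.

\bibitem{BB} P. Bennett and T. Bohman, \emph{A natural barrier in random greedy hypergraph matching}, Combin. Probab. Comput. \textbf{28} (2019), 816--825.

\bibitem{Bro} A. E. Brouwer, \emph{On the size of a maximum transversal in a Steiner triple system}, Canad. J. Math. \textbf{33} (1981), 1202--1204.

\bibitem{CGHW} Y. Chang, H. Ge, J. Han and G. Wang, \emph{Matching of given sizes in hypergraphs}, arXiv:2106.16068.

\bibitem{GJKKL} S. Glock, F. Joos, J. Kim, M. K\"uhn and L. Lichev, \emph{Conflict-free hypergraph matchings}, J. London Math. Soc. \textbf{109} (2024).

\bibitem{GK} S. Gould and T. Kelly, \emph{Advancing the R\"odl nibble: new bounds on matchings and the list chromatic index of hypergraphs}, arXiv:2511.11375.

\bibitem{Han1} J. Han, \emph{Near perfect matchings in $k$-uniform hypergraphs}, Combin. Probab. Comput. \textbf{24} (2015), 723--732.

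\bibitem{Han2} J. Han, \emph{Near perfect matchings in $k$-uniform hypergraphs II}, arXiv:1507.02362.

\bibitem{Han3} J. Han, \emph{Decision problem for perfect matchings in dense $k$-uniform hypergraphs}, Trans. Amer. Math. Soc. \textbf{369} (2017), 5197--5218.

\bibitem{JKV} A. Johansson, J. Kahn and V. Vu, \emph{Factors in random graphs}, Random Structures Algorithms \textbf{33} (2008), 1--28.

\bibitem{KKMO} D. Y. Kang, D. K\"uhn, A. Methuku and D. Osthus, \emph{New bounds on the size of nearly perfect matchings in almost regular hypergraphs}, J. London Math. Soc. \textbf{108} (2023).

\bibitem{KM} P. Keevash and R. Mycroft, \emph{A geometric theory for hypergraph matching}, Mem. Amer. Math. Soc. \textbf{233} (2015).

\bibitem{KPSY} P. Keevash, A. Pokrovskiy, B. Sudakov and L. Yepremyan, \emph{New bounds for Ryser's conjecture and related problems}, Trans. Amer. Math. Soc. Ser. B \textbf{9} (2022), 288--321.

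\bibitem{KOT} D. K\"uhn, D. Osthus and T. Townsend, \emph{Fractional and integer matchings in uniform hypergraphs}, European J. Combin. \textbf{38} (2014), 83--96.

\bibitem{Lee} H. Lee, \emph{Matching statistics in regular hypergraphs and applications}, arXiv:2611.17197.

\bibitem{Lur} Z. Luria, \emph{New bounds on the number of $n$-queens configurations}, arXiv:1705.05225.

\bibitem{MS} A. Milojevi\'c and B. Sudakov, \emph{Perfect matchings in hypergraphs and Feige's inequality}, arXiv:2610.10380.

\bibitem{Mon} R. Montgomery, \emph{A proof of the Ryser--Brualdi--Stein conjecture for large even $n$}, arXiv:2310.19779.

\bibitem{Rad} J. Radhakrishnan, \emph{An entropy proof of Bregman's theorem}, J. Combin. Theory Ser. A \textbf{77} (1997), 161--164.

\bibitem{RRS} V. R\"odl, A. Ruci\'nski and E. Szemer\'edi, \emph{Perfect matchings in large uniform hypergraphs with large minimum collective degree}, J. Combin. Theory Ser. A \textbf{116} (2009), 613--636.

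\bibitem{Vu} V. H. Vu, \emph{New bounds on nearly perfect matchings in hypergraphs: higher codegrees do help}, Random Structures Algorithms \textbf{17} (2000), 29--63.

\end{thebibliography}

\end{document}
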